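\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\begin{document}

\title{Tonelli's partial regularity theorem\\ for multiple integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Tonelli, minimizers of smooth, superlinear
one-dimensional variational problems with $L_{pp}>0$ are smooth outside a
closed null set. The Lagrangian needs no upper bound, and may depend on
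$(x,u)$ in any smooth way. We determine exactly when this remains true for
maps from a domain in $\R^n$, $n\ge2$, to $\R^N$ and for Lagrangians
$L(x,u,p)\ge\omega(|p|)$. It is true if and only if $N=1$ and either $n=2$
or $\int^\infty(t/\omega(t))^{1/(n-2)}\,dt<\infty$. In every other case
there is a minimizer that has no regular point at all.

For scalar problems in the plane we show that, as on the line, the singular
points are precisely those at which the minimizer has infinite slope.

We also prove a planar counterpart of the theorems of Ball and
Nadirashvili and of Sych\"ev on universal singular sets. For a uniformly
convex Lagrangian $F(x,p)$ on a smooth Jordan domain, one null set of the
first category contains the singularities of the minimizers for all smooth
boundary conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

The first partial regularity theorem of the calculus of variations is due
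to Tonelli~\cite{tonelli}. It concerns minimizers of
$\int_a^b L(x,u,u')\,dx$, where $L(x,y,p)$ is smooth, is superlinear in $p$
and satisfies $L_{pp}>0$. Every minimizer is smooth outside a closed set of
measure zero, and on that set its derivative is infinite. Nothing is assumed
about how fast $L$ grows, or about how its growth varies with $(x,y)$.

The one-dimensional theory is by now well developed. Clarke and
Vinter~\cite{CV} extended the theorem to systems. Ball and
Mizel~\cite{BM} found smooth Lagrangians with singular minimizers, and
Davie~\cite{davie} realized every compact null set as a singular set. Ball
and Nadirashvili~\cite{BN} considered the universal singular set, which
collects the singular points on the graphs of all minimizers of one
Lagrangian, and proved that it is of the first category.
Sych\"ev~\cite{sychev} proved that it is Lebesgue null. Cs\"ornyei,
Kirchheim, O'Neil, Preiss and Winter~\cite{CKOPW} explained both facts by
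showing that it is almost purely unrectifiable. They also found that
Tonelli's theorem survives under very weak hypotheses on $L$, the essential
one being a superlinear lower bound.

For multiple integrals
$$\F(u)=\int_\Omega L(x,u(x),Du(x))\,dx,\qquad u\colon\Omega\subset\R^n\to\R^N,$$
regularity theory has instead been built on upper bounds. The classical
results ask that $L$ lie between two multiples of the same power of $|p|$,
see~\cite{giusti}. When the upper power is much larger than the lower one,
even scalar minimizers may be singular. The first examples are those of
Giaquinta~\cite{giaquinta} and Marcellini~\cite{marcellini}. With dependence
on $x$ there are examples in the plane, with a Lavrentiev gap and with
fractal singular sets~\cite{zhikov,ELM,FMM}. The general partial regularity
theorems known to us, such as those of~\cite{AG,GK}, all keep an upper bound
that is tied to the lower one; see~\cite{mingione} for a survey. One is thus
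led to ask whether Tonelli's theorem, which needs no such bound, is only a
fact about ordinary differential equations.

We answer this question completely. Let $n\ge2$, let $\omega$ be convex and
superlinear, and consider all smooth Lagrangians with $L_{pp}>0$ and
$L\ge\omega(|p|)$. Theorem~\ref{main} says that all their minimizers are
smooth outside a closed null set if and only if $N=1$ and
\begin{equation}\label{cald}
n=2\qquad\text{or}\qquad n\ge3\text{ and }
\int^\infty\Bigl(\frac{t}{\omega(t)}\Bigr)^{1/(n-2)}dt<\infty .
\end{equation}
So for scalar problems in the plane Tonelli's hypotheses suffice as they
stand. In higher dimensions it is enough that $L\ge|p|^s$ for some $s>n-1$.
The Lagrangian may switch between this rate of growth and any faster one in
an arbitrary smooth dependence on $(x,y)$, and a Lavrentiev gap is allowed.
In all the remaining cases the theorem fails as badly as it can. For
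$N=1$ there is an autonomous example whose minimizer is unbounded on every
open set. For $N\ge2$, however large $\omega$ is, there is a H\"older
continuous minimizer that is Lipschitz on no open set.

More of the one-dimensional picture survives for scalar problems in the
plane. The singular points are exactly the points of infinite slope
(Theorem~\ref{slope}). For uniformly convex Lagrangians $F(x,p)$ there is
also a theory of universal singular sets, although boundary conditions now
form an infinite-dimensional space. For boundary values in a bounded subset
of $C^2$, the gradients of all the minimizers have a common majorant in
$L^2$, and all their singular sets lie in one closed null set
(Theorem~\ref{major}). It follows that all compact singular sets, on all
simply connected domains, lie in one null set of the first category
(Theorem~\ref{univ}). Unlike Theorems~\ref{main} and~\ref{slope}, these last
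two results are not a full extension of their one-dimensional models. We do
not know whether they hold when $L$ depends on $u$, or for rough boundary
values.

Several of our tools have well-known ancestors. That a minimizer is smooth
wherever it is close to an affine function is a variational relative of
Savin's theorem~\cite{savin} on flat viscosity solutions. Gebhard, Hirsch
and Kolumb\'an~\cite{GHK} used that theorem to prove partial regularity for
a particular degenerate planar functional. Our minimizers need not be
continuous, and we argue directly by De~Giorgi's method. Condition
\eqref{cald} is Calder\'on's embedding condition~\cite{calderon} in
dimension $n-1$. Its use on spheres to obtain differentiability of functions
obeying a maximum principle descends from Gehring and Lehto~\cite{GL};
see~\cite{onninen,KRSS}. Bounding a gradient in the plane by excluding
tangency with a family of special solutions is a classical device of minimal
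surface theory, see~\cite{FO}.

The paper is arranged as follows. Section~\ref{reg} contains the local
theory of scalar minimizers, which holds for every $\omega$. In
Section~\ref{str} we state the main theorems and prove their positive
assertions. The counterexamples are constructed in Section~\ref{ex}, which
can be read independently.

\subsection*{Basic notions and notation}

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is bounded and open. We write
$B(x,r)$ for an open ball, $B_r=B(0,r)$, $|E|$ for Lebesgue measure and
$w_+=\max(w,0)$. Suprema, oscillations and inequalities for Sobolev
functions are understood up to null sets. The letter $C$ denotes constants
that may change from line to line.

A \emph{growth function} is a convex non-decreasing function
$\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and
$\omega(t)/t\to\infty$ as $t\to\infty$. By a \emph{Lagrangian with growth
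$\omega$} we mean a function $L(x,y,p)$ on $\R^n\times\R^N\times\R^{N\times n}$
such that:
\begin{itemize}
\item $L$ is of class $C^\infty$;
\item the Hessian $L_{pp}$ is positive definite at every point;
\item $L(x,y,p)\ge\omega(|p|)$.
\end{itemize}
A map $u\in W^{1,1}(\Omega;\R^N)$ is a \emph{minimizer} on $\Omega$ if
$\F(u)<\infty$ and $\F(u)\le\F(v)$ whenever $v-u\in W_0^{1,1}(\Omega;\R^N)$.
Its restriction to an open subset is again a minimizer. By the direct
method, each map of finite energy shares its boundary values with some
minimizer. A point of $\Omega$ is \emph{regular} for $u$ if $u$ agrees
almost everywhere with a $C^\infty$ map near it. The other points form the
relatively closed \emph{singular set} $\Sigma(u)$.

For $N=1$, the local theory uses minimality mainly in the following form.

\begin{lem}\label{trunc}
Let $u$ be a scalar minimizer on $G$, and let $\psi$ be a Lipschitz function
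with $(u-\psi)_+\in W^{1,1}_0(G)$. For $t\ge0$ put $A_t=\{u>\psi+t\}$. Then
$$\int_{A_t}L(x,u,Du)\,dx\le\int_{A_t}L(x,\psi+t,D\psi)\,dx.$$
\end{lem}

\begin{proof}
Compare $u$ with $\min(u,\psi+t)$.
\end{proof}

Passing to $-u$ and $L(x,-y,-p)$ turns each one-sided statement of this kind
into its mirror image. We use the mirror images without comment.

\section{Comparison and regularity}\label{reg}

In this section $N=1$ and $L$ is a fixed Lagrangian with some growth
$\omega$. Constants may depend on $L$ and $\omega$. The reason that no upper
bound is needed is that our competitors, wherever they differ from $u$, have
bounded gradient. Large gradients of $u$ itself are estimated from below by
convexity.

\subsection{Level sets}

We first record De~Giorgi's iteration in a convenient form.

\begin{lem}\label{dg}
There is a constant $c_n$ with the following property. Let $G\subset\R^n$ be
bounded and open, $0\le w\in W^{1,1}_0(G)$, $s>0$ and
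$t_*=c_ns|\{w>0\}|^{1/n}$. If
$$\int_{\{w>t\}}|Dw|\,dx\le s|\{w>t\}|\quad\text{for }0\le t\le t_*,$$
then $w\le t_*$.
\end{lem}

\begin{proof}
Let $m(t)=\int(w-t)_+\,dx$, so that $m'(t)=-|\{w>t\}|$ for almost every $t$.
The H\"older and Sobolev inequalities give
$m(t)\le Cs|\{w>t\}|^{1+1/n}$ on $[0,t_*]$, with $C=C(n)$. Hence, as long as
$m>0$, the function $m^{1/(n+1)}$ decreases at a rate of at least
$(n+1)^{-1}(Cs)^{-n/(n+1)}$. Its initial value is at most
$(Cs)^{1/(n+1)}|\{w>0\}|^{1/n}$. So $m(t_*)=0$ if $c_n=(n+1)C$.
\end{proof}

The first consequence is an approximate maximum principle.

\begin{lem}\label{max}
For each $R>0$ there are $C,\delta>0$ such that, if $|x_0|,|y_0|\le R$,
$r<\delta$ and $u$ is a minimizer on $B(x_0,r)$ whose trace is at most
$y_0$, then $u\le y_0+Cr$ on $B(x_0,r)$.
\end{lem}

\begin{proof}
We have $|p|\le C+\omega(|p|)$. So Lemma~\ref{trunc} with $\psi=y_0$ shows
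that, for $0\le t\le1$,
$$\int_{\{u>y_0+t\}}|Du|\,dx\le\int_{\{u>y_0+t\}}\bigl(C+L(x,y_0+t,0)\bigr)\,dx
\le C|\{u>y_0+t\}|.$$
Apply Lemma~\ref{dg} to $(u-y_0)_+$, noting that $t_*\le Cr\le1$ if $\delta$
is small.
\end{proof}

The second consequence compares $u$ with approximate solutions of the
equation obtained by freezing $x$ and $y$.

\begin{lem}\label{comp}
For each $R\ge1$ there are $C,\delta>0$ with the following property. Let
$|x_0|,|y_0|\le R$, $0<r<\delta$ and $0\le\kappa<\delta$. Let
$G\subset B(x_0,r)$ be open and put $F=L(x_0,y_0,\cdot)$. Suppose that
\begin{enumerate}
\item $u$ is a minimizer on $G$ and $|u-y_0|\le Rr$;
\item $\psi$ is Lipschitz on $G$, $|\psi-y_0|\le Rr$, $|D\psi|\le R$ and
$(u-\psi)_+\in W^{1,1}_0(G)$;
\item $|F_p(D\psi)-\sigma|\le\kappa$ for some bounded divergence-free vector
field $\sigma$ on $G$.
\end{enumerate}
Then, with $A=\{u>\psi\}$,
$$\int_A|Du-D\psi|\,dx\le C(\kappa+\sqrt r)|A|
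\quad\text{and}\quad
u-\psi\le C(\kappa+\sqrt r)|A|^{1/n}.$$
\end{lem}

\begin{proof}
Let $|x-x_0|\le r$, $|y-y_0|\le3Rr$ and $|q|\le R$. There are $c,C_0>0$,
depending on $R$, such that for $|\xi|\le1$
$$|L(x,y,q+\xi)-F(q+\xi)|\le C_0r,\qquad
F(q+\xi)\ge F(q)+F_p(q)\cdot\xi+2c|\xi|^2.$$
For $|\xi|>1$ and $e=\xi/|\xi|$, convexity gives
\begin{align*}
L(x,y,q+\xi)&\ge L(x,y,q)+|\xi|\bigl(L(x,y,q+e)-L(x,y,q)\bigr)\\
&\ge F(q)-C_0r+F_p(q)\cdot\xi+(2c-2C_0r)|\xi|.
\end{align*}
So, if $2C_0\delta\le c$, then for every $\xi$
\begin{equation}\label{lower}
L(x,y,q+\xi)\ge F(q)+F_p(q)\cdot\xi+c\min(|\xi|^2,|\xi|)-C_0r.
\end{equation}

Let $A_t=\{u>\psi+t\}$ with $0\le t\le2Rr$; for larger $t$ this set is null.
Put $\xi=Du-D\psi$. Lemma~\ref{trunc} and~\eqref{lower} give
$$\int_{A_t}\bigl(F_p(D\psi)\cdot\xi+c\min(|\xi|^2,|\xi|)\bigr)\,dx\le2C_0r|A_t|.$$
Since $\int_{A_t}\sigma\cdot\xi\,dx=\int_G\sigma\cdot D(u-\psi-t)_+\,dx=0$,
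it follows that
$$c\int_{A_t}\min(|\xi|^2,|\xi|)\,dx\le\kappa\int_{A_t}|\xi|\,dx+2C_0r|A_t|.$$
Let $s=2\kappa/c+\sqrt r$, which is at most $1$ if $\delta$ is small. Then
$\min(|\xi|^2,|\xi|)\ge s|\xi|-s^2$, $\kappa\le cs/2$ and $r\le s^2$.
Therefore $\int_{A_t}|\xi|\,dx\le Cs|A_t|$. The case $t=0$ is the first
assertion, and the second follows from Lemma~\ref{dg}.
\end{proof}

\subsection{Improvement of flatness}

\begin{prp}\label{improve}
For each $R\ge1$ there are $\theta\in(0,\frac12)$ and $\eps_0>0$ with the
following property. Let $u$ be a minimizer on $B(x_0,r)$ and let $\ell$ be
affine, with $|x_0|,|\ell(x_0)|,|D\ell|\le R$. If
$r^{1/4}\le\eps\le\eps_0$ and $|u-\ell|\le\eps r$ on $B(x_0,r)$, then there
is an affine function $\ell'$ such that
$$|u-\ell'|\le\theta^{5/4}\eps r\quad\text{on }B(x_0,\theta r).$$
\end{prp}

\begin{proof}
The matrices $a=L_{pp}(x,y,q)$ with $|x|,|y|,|q|\le R$ form a compact set of
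positive definite matrices. So there is $C_1$ such that, for any such $a$
and any $\theta<\frac12$, each solution of $\Div(aDv)=0$ in $B_{3/4}$ with
$|v|\le1$ is within $C_1\theta^2$ of an affine function on $B_\theta$. Fix
$\theta$ with $C_1\theta^2\le\frac12\theta^{5/4}$.

If no $\eps_0$ works, there are counterexamples $u_k,x_k,r_k,\ell_k,\eps_k$
with $\eps_k\to0$. Note that $\sqrt{r_k}\le\eps_k^2$. Put
$F_k=L(x_k,\ell_k(x_k),\cdot)$ and $q_k=D\ell_k$; we may assume that
$D^2F_k(q_k)\to a$. The functions
$$v_k(z)=\frac{(u_k-\ell_k)(x_k+r_kz)}{\eps_kr_k},\qquad z\in B_1,$$
satisfy $|v_k|\le1$. We obtain a contradiction by showing that a subsequence
converges, uniformly on $B_{1/2}$, to a solution of $\Div(aDv)=0$ in
$B_{3/4}$.

Let $G\subset B_1$ be open, and let $\phi$ be a Lipschitz function with
$v_k\le\phi$ near $\partial G$ for large $k$. Put $\Lambda=\|D\phi\|_\infty$
and $A_k=\{z\in G:v_k>\phi\}$. For large $k$ we may use Lemma~\ref{comp},
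with $R+1$ in place of $R$, for
$$\psi(x)=\ell_k(x)+\eps_kr_k\,\phi\bigl((x-x_k)/r_k\bigr).$$
The constant field $\sigma=DF_k(q_k)$ allows $\kappa=C\Lambda\eps_k$, so
\begin{align}
\int_{A_k}|Dv_k-D\phi|\,dz&\le C(\Lambda+\eps_k)|A_k|,\label{f1}\\
\sup_G(v_k-\phi)&\le C(\Lambda+\eps_k)|A_k|^{1/n},\label{f2}
\end{align}
with $C$ independent of $\phi$. If moreover $\Div(aD\phi)=0$ in $G$, then
the field $\sigma=DF_k(q_k)+\eps_k\,aD\phi((x-x_k)/r_k)$ allows
$\kappa=o(\eps_k)$. In that case
\begin{equation}\label{f3}
\limsup_{k\to\infty}\,\sup_G(v_k-\phi)\le0.
\end{equation}

Use~\eqref{f1} with $G=B_1$ and a function $\phi$ that equals $-2$ on
$B_{3/4}$ and $2$ near $\partial B_1$. It shows that $v_k$ is bounded in
$W^{1,1}(B_{3/4})$. So we may assume that $v_k\to v$ in $L^1(B_{3/4})$. On
$B_{3/4}$ define
$$\overline v(z)=\lim_{\rho\to0}\limsup_{k\to\infty}\sup_{B(z,\rho)}v_k,\qquad
\underline v(z)=\lim_{\rho\to0}\liminf_{k\to\infty}\inf_{B(z,\rho)}v_k.$$
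The function $\overline v$ is upper semicontinuous. Suppose that
$G\Subset B_{3/4}$ is a smooth domain, that $\phi\in C^\infty(\overline G)$
solves $\Div(aD\phi)=0$, and that $\overline v<\phi$ on $\partial G$. By
compactness $v_k\le\phi$ near $\partial G$ for large $k$, so~\eqref{f3}
gives $\overline v\le\phi$ in $G$. Thus, in linear coordinates in which $a$
is the identity, $\overline v$ is subharmonic. Similarly $\underline v$ is
superharmonic.

Now let $z$ be a Lebesgue point of $v$ and let $\eta>0$. Use~\eqref{f2} with
$G=B(z,\rho)$ and $\phi(z')=v(z)+\eta+3|z'-z|^2/\rho^2$. Here
$\Lambda=6/\rho$ and
$$\limsup_{k\to\infty}|A_k|\le\frac1\eta\int_{B(z,\rho)}|v-v(z)|=o(\rho^n)
\quad\text{as }\rho\to0.$$
Hence $\overline v(z)\le v(z)+\eta$. Letting $\eta\to0$ and arguing
symmetrically, we get $\overline v=\underline v=v$ almost everywhere. So $v$
is both subharmonic and superharmonic as a distribution, and is therefore
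harmonic. A subharmonic or superharmonic function is at every point the
limit of its averages over small balls. Hence $\overline v=\underline v=v$
everywhere, which means that $v_k\to v$ locally uniformly.
\end{proof}

\begin{cor}\label{flat}
For each $R\ge1$ there is $\eps>0$ with the following property. Let $u$ be a
minimizer on $B(x_0,r)$, where $r\le\eps^4$, and let $\ell$ be affine, with
$|x_0|,|\ell(x_0)|,|D\ell|\le R$. If $|u-\ell|\le\eps r$ on $B(x_0,r)$, then
$u$ is smooth on $B(x_0,r/2)$.

In particular, a scalar minimizer is smooth near every point at which some
representative of it is differentiable.
\end{cor}

\begin{proof}
Take $\theta$ and $\eps_0$ from Proposition~\ref{improve} for $R+1$. Fix
$x\in B(x_0,r/2)$, and put $r_j=\theta^jr/2$ and $\eps_j=2\theta^{j/4}\eps$,
so that $r_j^{1/4}\le\eps_j$. Starting from $\ell_0=\ell$, the Proposition
gives affine functions $\ell_j$ with $|u-\ell_j|\le\eps_jr_j$ on $B(x,r_j)$.
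The induction can be continued for small $\eps$, because
$|\ell_{j+1}-\ell_j|\le2\eps_jr_j$ on $B(x,r_{j+1})$, and so $\ell_j(x)$ and
$D\ell_j$ stay within $C\eps$ of $\ell(x)$ and $D\ell$.

By Campanato's criterion, $u$ is locally of class $C^{1,1/4}$ on
$B(x_0,r/2)$. It therefore satisfies the weak Euler--Lagrange equation
there, and this equation is locally uniformly elliptic. Difference quotients
and Schauder estimates show that $u$ is smooth.
\end{proof}

\subsection{Tonelli regularity in the plane}\label{plane}

When $n=2$, the assumption of small oscillation in Corollary~\ref{flat} can
be weakened to bounded oscillation.

We recall two facts about a non-constant solution $w$ of $\Div(aDw)=0$ in a
Jordan domain, where $a$ is a smooth field of positive definite symmetric
matrices. Write $(\xi_1,\xi_2)^\perp=(-\xi_2,\xi_1)$, and define the
conjugate function $w^*$ by $Dw^*=(aDw)^\perp$.
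\begin{itemize}
\item[(P1)] The map $(w,w^*)$ is open and discrete. Its local degree is
positive at every point, and is at least $2$ at each critical point of $w$.
\item[(P2)] If $w$ is continuous up to the boundary, and the boundary splits
into two arcs on each of which $w$ is strictly monotone, then $w$ has no
interior critical point.
\end{itemize}
Both rest on the theorem of Hartman and Wintner~\cite{HW} that, after a
linear change of variables, $w$ behaves near each point like a harmonic
polynomial; see~\cite{aless} and~\cite[Chapter~16]{AIM}. They apply to the
difference $w=v_1-v_2$ of two smooth solutions of $\Div F_p(x,Dv)=0$, with
$$a=\int_0^1F_{pp}(x,Dv_2+tDw)\,dt,\qquad aDw=F_p(x,Dv_1)-F_p(x,Dv_2).$$

\begin{lem}\label{grad}
Let $F\in C^\infty(\R^2)$ be superlinear with $F_{pp}>0$, and let $T>0$.
There is $C$ such that every smooth solution of $\Div F_p(D\phi)=0$ in
$B_1\subset\R^2$ with $|\phi|\le T$ satisfies $|D\phi(0)|\le C$.
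\end{lem}

\begin{proof}
We may assume that $F_p(0)=0$. By convexity,
$F_p(p)\cdot p\ge F_p(p)\cdot q+F(p)-F(q)$. Take for $q$ a vector of length
$M$ in the direction of $F_p(p)$ and use superlinearity. This shows that for
each $M>0$ there is $C_M$ with
\begin{equation}\label{super}
F_p(p)\cdot p\ge M\bigl(|F_p(p)|+|p|\bigr)-C_M\quad\text{for all }p.
\end{equation}
Put $\sigma=F_p(D\phi)$. Fix a Lipschitz function $\psi$ equal to $-2T$ on
$B_{1/2}$ and to $2T$ outside $B_{3/4}$. Testing the equation with
$(\phi-\psi)_+$ gives
$$\int_{\{\phi>\psi\}}\sigma\cdot D\phi\le\|D\psi\|_\infty\int_{\{\phi>\psi\}}|\sigma|.$$
So~\eqref{super} with $M=\|D\psi\|_\infty+1$ yields
$\int_{B_{1/2}}(|\sigma|+|D\phi|)\le C$.

Let $f=(\phi,\phi^*)$, where $D\phi^*=\sigma^\perp$. There is
$\rho\in(\frac14,\frac12)$ such that the curve $f(\partial B_\rho)$ has
length at most $C$. By~(P1), $f$ is constant or open, so $f(0)$ lies in the
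convex hull of this curve. Hence $|f-f(0)|\le C$ on $\partial B_\rho$.

Let $q=D\phi(0)$ and $A=Df(0)$. Then $\det A=F_p(q)\cdot q$, and the norm of
$A$ is at most $|F_p(q)|+|q|$. By~\eqref{super}, the least singular value of
$A$ tends to infinity with $|q|$. So if $|q|$ exceeds a constant depending
only on $F$ and $T$, then $|Ax|>|f(x)-f(0)|$ on $\partial B_\rho$. The map
$h(x)=f(x)-f(0)-Ax$ then has the same degree over $0$ in $B_\rho$ as $-A$,
namely $1$. But $h=(w,w^*)$, where $w=\phi-\phi(0)-q\cdot x$ is a difference
of two solutions and $Dw(0)=0$. By~(P1) the degree is at least $2$, a
contradiction.
\end{proof}

\begin{prp}\label{bounded}
Let $n=2$. For each $R\ge1$ there is $\delta>0$ such that, if
$|x_0|,|y_0|\le R$, $r<\delta$ and $u$ is a minimizer on $B(x_0,r)$ with
$|u-y_0|\le Rr$, then $u$ is smooth on $B(x_0,\delta r)$.
\end{prp}

\begin{proof}
Otherwise there is a counterexample $u_k,x_k,y_k,r_k$ for each $\delta=1/k$.
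We may assume that $(x_k,y_k)\to(\bar x,\bar y)$. Put
$F=L(\bar x,\bar y,\cdot)$ and $v_k(z)=(u_k(x_k+r_kz)-y_k)/r_k$, so that
$|v_k|\le R$ on $B_1$.

Use Lemma~\ref{trunc} for the rescaling of a fixed Lipschitz function that
equals $-2R$ on $B_{3/4}$ and $2R$ near $\partial B_1$. It gives
$\int_{B_{3/4}}\omega(|Dv_k|)\le C$. By Fatou's lemma there is
$\rho\in(\frac12,\frac34)$ such that, along a subsequence, the $v_k$ are
absolutely continuous on $\partial B_\rho$ and
$\int_{\partial B_\rho}\omega(|Dv_k|)$ is bounded. Since $\omega$ is
superlinear, they are equicontinuous on this circle. We may therefore assume
that they converge uniformly on it.

Given $0<\eta<1$, choose a smooth function $g$ on $\partial B_\rho$ with
$|v_k-g|\le\eta$ for large $k$. It satisfies the bounded slope condition. So
there is a Lipschitz solution $\phi$ of $\Div F_p(D\phi)=0$ in $B_\rho$ with
boundary values $g$, and $\phi$ is smooth in $B_\rho$;
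see~\cite[Chapter~1]{giusti}. Apply Lemma~\ref{comp} and its mirror image to
the rescalings of $\phi\pm\eta$, with $\sigma$ the rescaling of
$F_p(D\phi)$. The constants of the Lemma depend on $\eta$ but not on $k$,
while $\kappa\to0$ and $r_k\to0$. Hence
$$|v_k-\phi|\le2\eta\quad\text{on }B_\rho\text{ for large }k.$$

By the maximum principle $|\phi|\le R+1$. Lemma~\ref{grad} bounds $|D\phi|$
on $B_{1/4}$, and then the interior estimates for uniformly elliptic
equations bound $|D^2\phi|$ on $B_{1/8}$. Let $C_2$ be a common bound; it
does not depend on $\eta$. Take $\eps$ from Corollary~\ref{flat} for
$R+C_2+1$. Choose $s\le\frac18$ with $C_2s\le\eps/2$, and then
$\eta\le\eps s/4$. For large $k$, the function $v_k$ is within $\eps s$ of
the tangent plane of $\phi$ at $0$ on $B_s$. So $u_k$ is smooth on
$B(x_k,sr_k/2)$, which is a contradiction once $1/k<s/2$.
\end{proof}

\section{The structure of singular sets}\label{str}

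The one-dimensional theory suggests three questions.
\begin{enumerate}
\item\label{q1} For which $n$, $N$ and $\omega$ is the singular set of every
minimizer null?
\item\label{q2} Does a minimizer have infinite slope at its singular points?
\item\label{q3} Can the exceptional set be chosen independently of the
boundary conditions?
\end{enumerate}

The first is settled by the main result of the paper.

\begin{thm}\label{main}
Let $n\ge2$ and $N\ge1$, and let $\omega$ be a growth function. The
following statements are equivalent.
\begin{itemize}
\item[\textup{(a)}] Every minimizer of every Lagrangian with growth $\omega$
is smooth outside a relatively closed set of measure zero.
\item[\textup{(b)}] Every such minimizer on a non-empty open set has at
least one regular point.
\item[\textup{(c)}] $N=1$ and condition~\eqref{cald} holds.
\end{itemize}
\end{thm}

For instance, if $n\ge3$ and $\omega(t)=t^{n-1}(\log t)^\gamma$ for large
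$t$, then~\eqref{cald} holds exactly when $\gamma>n-2$. The size of the
singular set in~(a) cannot in general be measured by a smaller dimension. If
$u_1$ is one of Davie's minimizers~\cite{davie} for a Lagrangian $L_1$, then
$u(x)=u_1(x_1)$ is a minimizer on a rectangle for $L_1(x_1,y,p_1)+p_2^2$, as
one sees slice by slice. Its singular set can have Hausdorff dimension two.

For question~(\ref{q2}) we have the following answer in the plane.

\begin{thm}\label{slope}
Let $n=2$ and $N=1$, and let $u$ be a minimizer of any Lagrangian. Then
$x_0\in\Sigma(u)$ if and only if
$$\lim_{r\to0}\frac1r\osc_{B(x_0,r)}u=\infty.$$
\end{thm}

\begin{proof}
At a regular point the quotient is bounded. Conversely, suppose that it is
bounded along a sequence $r_k\to0$. Then $u$ is bounded near $x_0$, and for
a suitable $R$ Proposition~\ref{bounded} applies on $B(x_0,r_k)$ for large
$k$.
\end{proof}

We turn to question~(\ref{q3}). In the next two theorems $n=2$, $N=1$, and
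the Lagrangian $L=F(x,p)$ does not depend on $y$ and is \emph{uniformly
convex}, that is, $F_{pp}\ge cI$ for some $c>0$. As before, there is no
upper bound.

\begin{thm}\label{major}
Let $F$ be as above, and let $\Omega$ be the interior of a smooth Jordan
curve. Let $\mathcal B\subset C^\infty(\partial\Omega)$ be bounded in
$C^2(\partial\Omega)$. Then there are a function $\Gamma\in L^2(\Omega)$ and
a relatively closed null set $S\subset\Omega$ such that every minimizer $u$
with boundary values in $\mathcal B$ satisfies
$$|Du|\le\Gamma\text{ almost everywhere}\qquad\text{and}\qquad\Sigma(u)\subset S.$$
\end{thm}

Before proving this, we use it to let the domain vary as well.

\begin{thm}\label{univ}
Let $F$ be as above. There is a set $S_F\subset\R^2$, a countable union of
closed null sets, with the following property. If $u$ is a minimizer on a
simply connected domain and $\Sigma(u)$ is compact, then
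$\Sigma(u)\subset S_F$. In particular, $S_F$ contains every isolated
singular point of every minimizer.
\end{thm}

\begin{proof}
Consider pairs $(K,O)$, where $K$ is a finite union of closed rational
squares and $O$ is a finite union of open ones. Whenever there is a smooth
Jordan domain $D$ with $K\subset D\Subset O$, choose one. This gives
countably many domains $D_j$. By the Riemann mapping theorem, each compact
subset of a bounded simply connected domain $\Omega$ lies in a smooth Jordan
domain compactly contained in $\Omega$. Hence it lies in some
$D_j\Subset\Omega$.

Let $S_{j,m}$ be the set given by Theorem~\ref{major} for $D_j$ and the
smooth functions of $C^2$ norm at most $m$. Let $S_F$ be the union of the
closed null sets $S_{j,m}\cup\partial D_j$. If
$\Sigma(u)\subset D_j\Subset\Omega$, then $u$ is smooth near $\partial D_j$,
and so $\Sigma(u)\subset S_{j,m}$ for some $m$.
\end{proof}

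To prove Theorem~\ref{main} we use the following result of
Calder\'on~\cite{calderon}; see also~\cite{cianchi}.

\begin{lem}\label{embed}
Let $m\ge2$, let $\omega$ be a growth function, and put
$J=\int^\infty(t/\omega(t))^{1/(m-1)}\,dt$.
\begin{enumerate}
\item If $J<\infty$, then each $w\in W^{1,1}(B_1)$, $B_1\subset\R^m$, with
$\int\omega(|Dw|)\le K$ has oscillation at most $C(m,\omega,K)$.
\item If $J=\infty$, there is an essentially unbounded function
$0\le w\in W^{1,1}(\R^m)$ of compact support with $\int\omega(|Dw|)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (a) implies (b). Theorems~\ref{scalar} and~\ref{system} below show
that (b) implies (c).

Assume (c), and let $u$ be a minimizer. We take the representative that
equals the limit superior of the averages over small balls wherever this is
finite, and is zero elsewhere. The function $\omega(|Du|)$ is integrable,
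and Sobolev functions are differentiable in the $L^1$ sense almost
everywhere. So for almost every $x_0$ there is $T$ such that, with
$y_0=u(x_0)$ and for all small $r$,
$$\int_{B(x_0,2r)}\Bigl(\omega(|Du|)+\frac{|u-y_0|}r\Bigr)\,dx\le Tr^n.$$
Choose $\rho\in(r,2r)$ such that the trace of $u$ on the sphere
$\partial B(x_0,\rho)$ is of class $W^{1,1}$ and the integral of the same
expression over this sphere is at most $Tr^{n-1}$.

Rescale both $x$ and $u$ by the factor $\rho$, which leaves the gradient
unchanged. If $n=2$, the oscillation of the rescaled function on the unit
circle is at most the integral of its derivative, and hence is bounded. If
$n\ge3$, it is bounded by Lemma~\ref{embed} with $m=n-1$. (Apply the Lemma
in finitely many charts, to a fixed small multiple of the function.) The
mean of $|u-y_0|$ over the sphere is at most $Cr$. In both cases, therefore,
$|u-y_0|\le Cr$ on $\partial B(x_0,\rho)$, with $C$ independent of $r$. By
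Lemma~\ref{max}, a bound of the same form holds almost everywhere in
$B(x_0,\rho)$, and so everywhere in it by our choice of representative.

We have shown that
$$\limsup_{x\to x_0}\frac{|u(x)-u(x_0)|}{|x-x_0|}<\infty
\quad\text{for almost every }x_0.$$
By Stepanov's theorem~\cite[3.1.9]{federer}, $u$ is differentiable almost
everywhere. By Corollary~\ref{flat}, almost every point is regular.
\end{proof}

Two observations lie behind Theorem~\ref{major}. By~(P2), the gradient of a
minimizer at any point is enclosed by the gradients, at that point, of a
single closed curve of special minimizers. And since the least energy is a
convex function of the boundary values, this curve of gradients has finite
length at almost every point.

\begin{proof}[Proof of Theorem~\ref{major}]
We may assume that $F_{pp}\ge I$. We first approximate $F$ from below, which
is the correct side in the presence of a Lavrentiev gap. Let $x$ range over
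a compact neighbourhood of $\overline\Omega$. The function
$H=F-\frac14|p|^2$ is convex in $p$, and $H\ge\frac18|p|^2-C_0$ for some
$C_0$. Put
$$H_k(x,p)=\max\Bigl(\tfrac18|p|^2-C_0,\ \max_{|q|\le k}
\bigl(H(x,q)+H_p(x,q)\cdot(p-q)\bigr)\Bigr).$$
These functions are continuous, are convex in $p$, and increase to $H$. Each
equals $\frac18|p|^2-C_0$ for large $|p|$. Mollifying $\frac14|p|^2+H_k$ in
$(x,p)$, we obtain smooth functions $F_k$ such that, for
$x\in\overline\Omega$,
$$\bigl|F_k-\tfrac14|p|^2-H_k\bigr|\le\frac1k,\qquad(F_k)_{pp}\ge\tfrac12I,$$
and $F_k-\frac38|p|^2$ is constant for large $|p|$.

For smooth boundary values $g$, the minimizer $u_g^k$ for $F_k$ belongs to
$C^\infty(\overline\Omega)$, see~\cite[Chapter~15]{GT}. By the implicit
function theorem it depends smoothly on $g$, as an element of
$C^2(\overline\Omega)$, when $g$ varies in a finite-dimensional space.

Let $u_g$ be the minimizer for $F$, which is unique by strict convexity. We
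claim that $u_g^k\to u_g$ weakly in $W^{1,2}(\Omega)$. Indeed,
$$\int_\Omega F_k(x,Du^k_g)\le\int_\Omega F_k(x,Du_g)\le\F(u_g)+|\Omega|/k,$$
so the sequence is bounded in $W^{1,2}$. If $\tilde u$ is a weak limit
point, lower semicontinuity gives
$\int(\frac14|D\tilde u|^2+H_j(x,D\tilde u))\le\F(u_g)$ for each $j$. By
monotone convergence $\F(\tilde u)\le\F(u_g)$, and so $\tilde u=u_g$.

Parametrize $\partial\Omega$ smoothly by $s\in\R/2\pi\mathbb Z$. Choose
$K>0$ with $|g'|,|g''|\le K$ for all $g\in\mathcal B$, and let
$Q=[-3K,3K]^2$. For $\lambda\in\R^2$ let $v^k_\lambda$ be the minimizer for
$F_k$ with boundary values $g_\lambda(s)=\lambda_1\cos s+\lambda_2\sin s$.
Put
$$\Gamma_k(x)=\max_{\lambda\in\partial Q}|Dv^k_\lambda(x)|.$$
We show that
\begin{equation}\label{enclose}
|Du^k_g(x)|\le\Gamma_k(x)\quad\text{for all }g\in\mathcal B\text{ and }x\in\Omega.
\end{equation}

Fix $k$, $g$ and $x$. If $\lambda\ne\mu$, then $g_\lambda-g_\mu$ has exactly
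two critical points, so $Dv^k_\lambda(x)\ne Dv^k_\mu(x)$ by~(P2). Thus the
continuous map $\lambda\mapsto Dv^k_\lambda(x)$ is injective. Its
restriction $\gamma$ to $\partial Q$ therefore has winding number $\pm1$
about $Dv^k_0(x)$.

Next let $\lambda\in\partial Q$ and $0\le t\le1$. Write
$g_\lambda=|\lambda|\cos(s-s_0)$, where $|\lambda|\ge3K$. The derivative of
$g_\lambda-tg$ can vanish only on the two arcs where
$|\sin(s-s_0)|\le\frac13$, and on these arcs the second derivative does not
vanish. So $g_\lambda-tg$ has exactly two critical points, and~(P2) gives
$Du^k_{tg}(x)\ne Dv^k_\lambda(x)$. Hence the path $t\mapsto Du^k_{tg}(x)$,
which starts at $Dv^k_0(x)$, never meets $\gamma$. It follows that $\gamma$
has non-zero winding number about $Du^k_g(x)$. This point therefore lies in
the convex hull of $\gamma$, which proves~\eqref{enclose}.

To estimate $\Gamma_k$, put $e_k(\lambda)=\int_\Omega F_k(x,Dv^k_\lambda)\,dx$.
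Comparison with a smooth extension of $g_\lambda$ that is linear in
$\lambda$ shows that $|e_k|\le C$ on $2Q$, with $C$ independent of $k$. The
same bound holds for $\|Dv^k_\lambda\|_{L^2}$. Let $\lambda(t)$ run with
unit speed along a line containing a side of $Q$, and denote differentiation
of $v=v^k_{\lambda(t)}$ in $t$ by a dot. Then $\ddot v=0$ on
$\partial\Omega$, so the Euler--Lagrange equation gives
$$\frac{d^2}{dt^2}e_k(\lambda(t))
=\int_\Omega(F_k)_{pp}(x,Dv)\,D\dot v\cdot D\dot v\,dx
\ge\frac12\int_\Omega|D\dot v|^2\,dx.$$
In particular $e_k(\lambda(t))$ is convex. As it is bounded on the part of
the line lying in $2Q$, its first derivative is bounded on the side of $Q$.
Integrating over the four sides, we find
$$\int_{\partial Q}\int_\Omega|D\dot v|^2\,dx\,dt\le C.$$
If $\lambda_0$ is a corner of $Q$, then
$\Gamma_k\le|Dv^k_{\lambda_0}|+\int_{\partial Q}|D\dot v|\,dt$. So
$\Gamma_k$ is bounded in $L^2(\Omega)$. Let $\Gamma$ be the weak limit of a
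subsequence. For $g\in\mathcal B$ and measurable $E\subset\Omega$,
\eqref{enclose} and weak lower semicontinuity give
$\int_E|Du_g|\le\int_E\Gamma$. Hence $|Du_g|\le\Gamma$ almost everywhere.

Finally, let $S$ be the closure in $\Omega$ of
$\bigcup_{g\in\mathcal B}\Sigma(u_g)$. For almost every $x_0\in\Omega$ there
is $T$ with $\int_{B(x_0,2r)}\Gamma\le Tr^2$ for all small $r$. For each
$g\in\mathcal B$ there is then a circle about $x_0$, of radius between $r$
and $2r$, on which $u_g$ oscillates by at most $Tr$. Since $F$ does not
depend on $y$, we may subtract a constant from $u_g$. Lemma~\ref{max} then
gives $|u_g|\le Cr$ on $B(x_0,r)$, with $C$ independent of $g$ and $r$. By
Proposition~\ref{bounded}, all the $u_g$ are smooth on one and the same
neighbourhood of $x_0$. So $x_0\notin S$, and $S$ is null.
\end{proof}

\begin{rem}
Singularities do occur under the hypotheses of Theorems~\ref{major}
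and~\ref{univ}. Let $0<\alpha<1$ and write $x|x|^{\alpha-1}=(u,v)$ for
$x\in\R^2$. The field $\sigma=\frac2\alpha(v_{x_2},-v_{x_1})$ is
divergence-free and locally square integrable. The field $\tau=\sigma-Du$
satisfies $|\tau|\le C|x|^{\alpha-1}$ and
$\tau\cdot Du\ge|x|^{2\alpha-2}$. Choose a smooth convex $\beta\ge0$ with
$\beta=0$ on $(-\infty,-1]$ and $\beta'(0)=1$, and put
$$F(x,p)=\tfrac12|p|^2+\beta\bigl(\tau(x)\cdot(p-Du(x))\bigr),\qquad
F(0,p)=\tfrac12|p|^2.$$
For bounded $p$ the second term vanishes near $x=0$, so $F$ is smooth. Since
$F_p(x,Du)=\sigma$, convexity shows that $u$ is a minimizer on $B_1$. It is
singular at the origin. The construction follows the calibration scheme
of~\cite[Section~4]{CKOPW}.
\end{rem}

\section{Lagrangians with nowhere regular minimizers}\label{ex}

It remains to show that Tonelli's theorem fails outside the range given in
Theorem~\ref{main}. In this section $\Omega=(0,1)^n$.

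\begin{thm}\label{scalar}
Let $n\ge3$ and $N=1$, and suppose that the integral in~\eqref{cald}
diverges. Then there is a Lagrangian $L=L(p)$ with growth $\omega$ that has
a minimizer on $\Omega$ which is essentially unbounded on every non-empty
open set.
\end{thm}

\begin{thm}\label{system}
Let $n\ge2$ and $N\ge2$, and let $\omega$ be any growth function. Then there
is a Lagrangian with growth $\omega$ that has a H\"older continuous
minimizer on $\Omega$ which is not Lipschitz on any non-empty open set.
\end{thm}

In both constructions a dense family of irregularities in the boundary
values is carried across the whole domain. In the scalar case they are thin
spikes, which persist because variation along them is very expensive. This
is the mechanism of the examples in~\cite{giaquinta,marcellini}. For systems
we use steep wells around a prescribed graph, as in the one-dimensional
constructions of~\cite{BM,davie}. A scalar function can leave such a well by
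truncation. A vector-valued one cannot, if the well follows a map that is
nearly holomorphic, because of unique continuation.

We use one simple observation in both proofs. Let $\varrho$ be an even
mollifier supported in the unit ball of $\R^{N\times n}$, and put
$$F_\omega=\omega(|\cdot|)*\varrho+\sqrt{1+|\cdot|^2}.$$
This function is smooth and has positive definite Hessian, and by Jensen's
inequality
\begin{equation}\label{smooth}
\omega(|p|)\le F_\omega(p)\le\omega(|p|+1)+1+|p|.
\end{equation}

\subsection{Proof of Theorem~\ref{scalar}: a scalar minimizer that is
nowhere bounded}

Write $x=(x',x_n)$ and $\Omega'=(0,1)^{n-1}$. Let $w$ be given by the second
part of Lemma~\ref{embed} with $m=n-1$. After a translation, $w$ is
essentially unbounded in every neighbourhood of the origin. Let $(a_j)$ be
dense in $\Omega'$, and put
$$\phi(x')=\sum_{j\ge1}2^{-j-1}w(x'-a_j).$$
This function is essentially unbounded in every open subset of $\Omega'$. By
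convexity,
$$\omega(|D\phi|+1)\le\tfrac12\omega(2)+\sum_{j\ge1}2^{-j-1}\omega\bigl(|Dw(x'-a_j)|\bigr).$$
So by~\eqref{smooth} the function $u_0(x)=\phi(x')$ has
$E:=\int_\Omega F_\omega(Du_0)\,dx<\infty$.

Let $U_1,U_2,\dots$ be a base of non-empty open subsets of $\Omega'$, and put
$$m_k=\min_{j\le k}|U_j\cap\{\phi>2k\}|>0.$$
Choose an even, smooth, convex function $G$ on $\R$ with $G(0)=0$ and
$G(k)\ge k/m_k$ for all $k\in\N$. Let $L(p)=F_\omega(p)+G(p_n)$. Then
$\F(u_0)=E$, so a minimizer $u$ with the boundary values of $u_0$ satisfies
$$\int_\Omega G(u_{x_n})\,dx\le E.$$

Suppose that $|u|\le T$ on $U_j\times I$ for some open interval
$I\subset(0,1)$, and let $k\ge\max(j,T)$. For almost every
$x'\in U_j\cap\{\phi>2k\}$, the absolutely continuous function $u(x',\cdot)$
starts above $2k$ and takes a value not exceeding $k$. By Jensen's
inequality, $\int_0^1G(u_{x_n}(x',t))\,dt\ge G(k)$. Hence
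$E\ge m_kG(k)\ge k$, which is false for large $k$.\qed

\subsection{Proof of Theorem~\ref{system}: a system whose minimizer is
nowhere Lipschitz}

Enlarging $\omega$, we may assume that $\omega(t)\ge t^{n+1}$. Then maps
with $\int_\Omega F_\omega(Du)\le E$ have a common H\"older modulus on
$\overline\Omega$, and we always take their continuous representatives. Fix
a smooth convex function $b$ on $\R$ with $b=0$ on $(-\infty,0]$ and
$0<b'\le1$ on $(0,\infty)$. For $k\in\N$ put $\beta_k(p)=b(|p|-k)$. This
function is smooth and convex, is at most $|p|$, and vanishes exactly when
$|p|\le k$.

The following lemma is the inductive step.

\begin{lem}\label{wall}
Let $v\in C^\infty(\R^n;\R^N)$, $k\in\N$, $z\in\Omega$ and $\eps,E>0$. There
are $\tilde v\in C^\infty(\R^n;\R^N)$ and $0<\eta\le2^{-k}$ such that
\begin{enumerate}
\item $|\tilde v-v|\le\eps$ on $\R^n$ and
$\int_\Omega F_\omega(D\tilde v)\le\int_\Omega F_\omega(Dv)+\eps$;
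\item if $u\in W^{1,1}(\Omega;\R^N)$ satisfies
$$\int_\Omega F_\omega(Du)\le E,\qquad
\int_\Omega|u-\tilde v|^2\beta_k(Du)\le\eta E$$
and $|u-\tilde v|\le\eta$ on $\partial\Omega$, then $u$ is not
$k$-Lipschitz on $\Omega\cap B(z,1/k)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=k+\sup_\Omega|Dv|$. Fix a smooth function $\chi$ that equals $1$ on
$[-1,1]$ and vanishes outside $[-2,2]$. For $d>0$ put
$$h(x)=30Kd\,\chi\Bigl(\frac{x_1-z_1}d\Bigr)\exp\Bigl(\frac{x_1-z_1+ix_2}d\Bigr),
\qquad\tilde v=v+(\operatorname{Re}h,\operatorname{Im}h,0,\dots,0).$$
Then $|h|\le CKd$ and $|Dh|\le CK$, and $h$ vanishes outside a slab of width
$4d$. So (i) holds for small $d$. We also require that $0<z_1-d<z_1+d<1$. On
the slab $P=\{|x_1-z_1|<d\}$, the function $h$ is holomorphic in $x_1+ix_2$,
and its complex derivative satisfies $|h'|\ge10K$.

Suppose that (ii) fails for every small $\eta$. Then counterexamples for a
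sequence $\eta\to0$ converge, uniformly and weakly in $W^{1,n+1}$, to a map
$u$. This map equals $\tilde v$ on $\partial\Omega$ and is $k$-Lipschitz on
$\Omega\cap B(z,1/k)$. By lower semicontinuity,
$\int_\Omega|u-\tilde v|^2\beta_k(Du)=0$. Thus $|Du|\le k$ almost everywhere
on $\{u\ne\tilde v\}$.

Let $W$ consist of the first two components of $u-\tilde v$, extended by
zero outside $\Omega$. Then $W$ is continuous and belongs to
$W^{1,n+1}(\R^n;\R^2)$. At almost every point of $P$, its derivative with
respect to $(x_1,x_2)$ is either zero or within distance $K$ of the
conformal matrix that represents $-h'$. In the second case it has positive
determinant, and the ratio of its singular values is at most $11/9$.

So for almost every $(x_3,\dots,x_n)$, the map $W$ is quasiregular on the
planar strip $\{(x_1,x_2):|x_1-z_1|<d\}$. It vanishes for $x_2<0$. A
non-constant quasiregular map of a planar domain is discrete, by the
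Sto\"{\i}low factorization~\cite[Section~5.5]{AIM}. Hence $W=0$ on each such
strip, and by continuity on all of $P$. The first two components of $u$
therefore agree with those of $\tilde v$ near $z$. Their derivative at $z$
has operator norm at least $9K>k$, a contradiction.
\end{proof}

Let $(z_k)$ be dense in $\Omega$. Put $E_0=F_\omega(0)+2$ and $E=2E_0$.
Starting from $v_0=0$, define $v_k$ and $\eta_k$ recursively by applying
Lemma~\ref{wall} to $v_{k-1}$, $k$, $z_k$, $E$ and
$$\eps=2^{-k}\min(1,\eta_1,\dots,\eta_{k-1}).$$
The maps $v_k$ converge uniformly to a map $v$ with $|v-v_k|\le\eta_k$. By
lower semicontinuity $v\in W^{1,n+1}(\Omega;\R^N)$ and
$\int_\Omega F_\omega(Dv)\le F_\omega(0)+1$. Since $F_\omega(p)\ge|p|$, also
$\int_\Omega|Dv|\le E_0$. Define
$$L(x,y,p)=F_\omega(p)+\sum_{k\ge1}\frac1{\eta_k}|y-v_k(x)|^2\beta_k(p).$$
On bounded sets of $p$ only finitely many terms are non-zero. So $L$ is a
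Lagrangian with growth $\omega$, and
$$\F(v)\le E_0+\sum_{k\ge1}\eta_kE_0\le E.$$

Let $u$ be a minimizer with the boundary values of $v$. It is H\"older
continuous, and $\F(u)\le E$. Hence, for every $k$, it satisfies the
hypotheses of Lemma~\ref{wall}(ii) with $\tilde v=v_k$ and $\eta=\eta_k$. So
$u$ is not $k$-Lipschitz on $\Omega\cap B(z_k,1/k)$. Every non-empty open
subset of $\Omega$ contains $B(z_k,1/k)$ for infinitely many $k$, and
therefore $u$ is not Lipschitz on it.\qed

\end{document}
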